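# Kernel summation below the numerical rank via planar proxy points

Claude

*Autonomous unpublished manuscript*

**Abstract.** At accuracy $2^{-p}$, well-separated blocks of the three-dimensional Laplace kernel have numerical rank of order $p^2$. The cost of summing this kernel over $n$ points has accordingly stood at $O(np^2)$ operations since the 1990s. We show that $O(np\log^2p)$ operations suffice, for every point set. A contour integral writes the kernel as a sum of $O(p)$ Cauchy kernels of planar projections, and this number is optimal. Proxy points on circles then compress each Cauchy kernel explicitly. The resulting basis matrices still have order $p^2$ columns, but they can be applied at a cost of nearly $p$ per row. The same bound holds for the Yukawa, low-frequency Helmholtz, Stokes, and anisotropic elasticity kernels. Numbers with $O(p)$ bits are enough, so the bit complexity of the Coulomb $n$-body sum drops from about $np^3$ to $O(np^2\log^3p)$. For general analytic kernels and quasi-uniform points in any dimension, we also reduce the cost per point to essentially the square root of the expansion length.

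## 1. Introduction

This paper concerns the product of a kernel matrix with a vector. Given distinct points $X=\{x_j\}_{j=1}^n$ in the unit cube and charges $q_j$, we want to compute

$$u_i=\sum_{j\ne i}\kappa(x_i-x_j)\,q_j,\qquad i=1,\dots,n, \tag{1.1}$$

to accuracy $2^{-p}$. The main example is $\kappa(x)=1/|x|$ in $\mathbb R^3$. Such sums dominate the cost of particle simulations and of iterative solvers for integral equations.

The fast multipole method (FMM) [10] replaces the blocks between well-separated sets by low-rank products. For $1/|x|$ in $\mathbb R^3$, the rank is of order $p^2$, the number of spherical harmonics of degree below $p$. Every point contributes one row of that length to a basis matrix. Faster translation operators [4, 5, 11] do not shorten these rows, so the total cost remains of order $np^2$. Kernel-independent methods use at least as many basis functions [24], and those based on tensor-product expansions in $\mathbb R^d$ use order $p^d$ [6, 13].

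More is known in the plane, where the Laplace kernel reduces to the Cauchy kernel and fast polynomial arithmetic applies [8, 18]. Reif and Tate [19] obtained $O(n\log^2p)$ operations in two dimensions, but $O(np^2)$ in three. To our knowledge, the latter bound has not been improved.

The *proxy point method* builds a basis matrix by evaluating the kernel at auxiliary points. Ye, Xia, and Ying [23] derived it by contour integration for integer powers of the planar Cauchy kernel. They obtained explicit factors and exact error formulas, and they proposed the extension to other kernels and higher dimensions. Error analyses are also available for the three-dimensional Laplace kernel [22] and for analytic kernels in the complex plane [17]. These results concern the accuracy of the compression and do not change the cost of (1.1).

We show that the planar method gives an explicit compression of the standard three-dimensional kernels, and that this compression is much cheaper to apply than its rank suggests. Algorithm 1.1 shows the idea for one block.

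> **Algorithm 1.1.** *Product with a well-separated block of a three-dimensional kernel*
>
> 1. Approximate the kernel by $O(p)$ scaled Cauchy kernels of planar projections of the points. ▷ Section 2
> 2. In each plane, compress the Cauchy kernel with $O(p)$ proxy points on a circle. ▷ Section 3
> 3. Apply each factor as a scaled Cauchy matrix, without forming it. ▷ Section 3

Our main results are the following.

1. The kernels named in the abstract have expansions with $O(p)$ planar Cauchy terms (Theorem 2.4). For the Laplace kernel, we give the exact error and show that the order $p$ cannot be lowered.
2. For these kernels and every point set, the sums (1.1) can be computed with $O(np\log^2p)$ operations and $O(np)$ function evaluations, after a tree construction (Theorem 4.2).
3. For $p$-bit input and output, the whole computation, including the tree, takes $O(np^2\log^3p)$ bit operations (Theorem 4.3). Thus the gain does not rely on exact arithmetic.
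4. For quasi-uniform points in $\mathbb R^d$, the cost per point is $O(p^{d/2+\delta})$ for general analytic kernels and $O(p^{(d-1)/2+\delta})$ for the Laplace kernel, in units of $p$ bit operations (Corollary 5.3). Here $\delta>0$ is arbitrary. The usual exponents are $d$ and $d-1$.

Several ingredients are classical. Representations of solutions by functions of complex linear forms go back to Fredholm [7], Whittaker [21], and Bateman [1]. The fast Cauchy product is due to Gerasoulis [8], and fast polynomial arithmetic was brought into the planar FMM in [18, 19]. Section 5 uses the modular technique of Kedlaya and Umans [14]. What is new is the use of the integral representations to obtain structured basis matrices, the multilevel scheme with only $O(n/p)$ expansions for arbitrary point sets, and the resulting complexity bounds. These bounds are asymptotic, and we make no claim about running times in double precision.

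Section 2 treats the approximation of the kernel functions, and Section 3 the compression of one block. The multilevel algorithm is analyzed in Section 4. Section 5 covers general kernels and higher dimensions. We use the following notation.

- $\mathbf i=\sqrt{-1}$, $|x|$ is the Euclidean norm, and $\zeta\cdot x=\sum_j\zeta_jx_j$, without conjugation.
- For each of the six *directions* $\nu=\pm e_1,\pm e_2,\pm e_3$, let $\mathcal K_\nu=\{x\in\mathbb R^3\setminus\{0\}:\nu\cdot x\ge|x|/2\}$.
- A *box* $B$ is a half-open dyadic subcube of the unit cube. It has center $c_B$ and side $h_B=2^{-l}$, where $l$ is its *level*.
- An *operation* is an arithmetic operation, a comparison, or a memory access. We take $p\ge2$. The constants $C$, $c$, and those in $O(\cdot)$ do not depend on $n$, $p$, or the points.

## 2. Planar expansions of three-dimensional kernels and their accuracy

### 2.1. Derivation via contour integration

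Let $x=(x_1,x_2,x_3)$ with $x_3>0$, and put $w=x_1+\mathbf ix_2$. Define

$$a(\tau)=x_3+\frac{\mathbf i}{2}\Big(\tau\bar w+\frac w\tau\Big),\qquad b(\tau)=x_3+\mathbf i\tau\bar w,\qquad \tau_*=\frac{-\mathbf iw}{|x|+x_3}.$$

Both $a(\tau)$ and $b(\tau)$ are linear in $x$. For $\tau=e^{\mathbf i\theta}$,

$$a(\tau)=x_3+\mathbf i(x_1\cos\theta+x_2\sin\theta)$$

is the orthogonal projection of $x$ onto a vertical plane, viewed as a complex number.

**Lemma 2.1.** *For every entire function $f$ and every $x$ with $x_3>0$,*

$$\frac{f(|x|)}{|x|}=\frac1{2\pi\mathbf i}\oint_{|\tau|=1}\frac{f(b(\tau))}{a(\tau)}\,\frac{d\tau}{\tau}. \tag{2.1}$$

*Proof.* We have $|\tau_*|^2=(|x|-x_3)/(|x|+x_3)<1$ and $b(\tau_*)=|x|$. Multiplying out shows that

$$a(\tau)=\tfrac12(|x|+x_3)(1-\tau_*/\tau)(1+\bar\tau_*\tau).$$

Since $1+|\tau_*|^2=2|x|/(|x|+x_3)$, it follows that

$$\frac{|x|}{a(\tau)}=\frac1{1-\tau_*/\tau}-\frac{\bar\tau_*\tau}{1+\bar\tau_*\tau}. \tag{2.2}$$

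Multiply by $f(b(\tau))$ and average over the unit circle. By the Cauchy integral formula, the first term gives $f(b(\tau_*))$. The second term is holomorphic in the disk and vanishes at $0$, so it gives zero. ∎

For $f=1$, (2.1) is a case of Whittaker's formula [21]. It is also the plane wave representation of [11] with the radial integral evaluated exactly. Discretizing the radial integral would hide the Cauchy structure that we need.

### 2.2. Approximation error analysis

Let $\tau_m=e^{2\pi\mathbf im/M}$ for $m=1,\dots,M$.

**Theorem 2.2.** *Let $x\in\mathcal K_{e_3}$. Then*

$$\frac1M\sum_{m=1}^M\frac1{a(\tau_m)}=\frac{1+\varepsilon(x)}{|x|},\qquad \varepsilon(x)=\frac{\tau_*^M}{1-\tau_*^M}+\frac{(-\bar\tau_*)^M}{1-(-\bar\tau_*)^M},$$

*and $|\varepsilon(x)|\le 2/(3^{M/2}-1)$. Moreover, for every $\lambda\in\mathbb C$,*

$$\bigg|\frac{e^{\lambda|x|}}{|x|}-\frac1M\sum_{m=1}^M\frac{e^{\lambda b(\tau_m)}}{a(\tau_m)}\bigg|\le\frac{28\,e^{2|\lambda||x|}}{|x|\,\big((3/2)^M-1\big)}. \tag{2.3}$$

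*Proof.* For $|t|<1$, the averages of $1/(1-t\tau_m)$ and $1/(1-t/\tau_m)$ over $m$ both equal $1/(1-t^M)$. Together with (2.2), this gives the formula for $\varepsilon$. Its bound follows because $|\tau_*|\le3^{-1/2}$ on $\mathcal K_{e_3}$.

On the annulus $2/3\le|\tau|\le3/2$, both $|\tau_*/\tau|$ and $|\tau_*\tau|$ are at most $\sqrt3/2$. Hence $|1/a|\le14/|x|$ there, by (2.2). Also $|b|\le2|x|$ there. For a holomorphic function bounded by $A$ on this annulus, the trapezoidal rule approximates the mean over the unit circle within $2A/((3/2)^M-1)$ [20]. This proves (2.3). ∎

The next definition records what the algorithm needs.

**Definition 2.3.** A kernel $\kappa$ has *planar expansions* if there are constants $C$ and $\sigma\in(0,1]$ with the following property. For every $p$ and every direction $\nu$, there are at most $Cp$ triples $(\omega_m,\zeta_m,\eta_m)\in\mathbb C\times\mathbb C^3\times\mathbb C^3$ such that

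$$\bigg|\kappa(x)-\sum_m\omega_m\frac{e^{\eta_m\cdot x}}{\zeta_m\cdot x}\bigg|\le\frac{2^{-p}}{|x|},\qquad x\in\mathcal K_\nu,\quad |x|\le2. \tag{2.4}$$

The triples satisfy $|\omega_m|\le2^{Cp}$, $|\eta_m|\le Cp$, $|\zeta_m\cdot x|\le|x|$ on $\mathbb R^3$, and $|\zeta_m\cdot x|\ge\sigma|x|$ on $\mathcal K_\nu$.

When $x$ is replaced by $x_i-x_j$, each term of (2.4) becomes a planar Cauchy matrix with diagonal scalings on both sides.

**Theorem 2.4.** *The following kernels have planar expansions.*

*(a) The kernels $|x|^je^{\lambda|x|}$, where $j\ge-1$ is a fixed integer and $\lambda\in\mathbb C$. The parameter $\lambda$ may vary with $p$, provided $|\lambda|=O(p)$.*

*(b) The inverse Fourier transform of $F/G$, where $F$ and $G$ are homogeneous polynomials, $\deg G=\deg F+2$, and $G$ has no zero in $\mathbb R^3\setminus\{0\}$.*

Part (a) includes the Laplace, Yukawa, Helmholtz, biharmonic, and half-integer Matérn kernels. Part (b) includes the entries of the Stokeslet. It also includes the entries of the fundamental matrix of any homogeneous second-order elliptic system with constant coefficients, such as anisotropic elasticity.

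*Proof.* Both classes are invariant under rotations, so we take $\nu=e_3$.

(a) For $j=-1$, use (2.3) with $M=O(p)$, and note that $|x|/2\le x_3\le|a(\tau_m)|\le|x|$. For $j\ge0$, write the kernel as $|x|^{j+1}\cdot e^{\lambda|x|}/|x|$ and replace $|x|^{j+1}$ by $((e^{\delta|x|}-1)/\delta)^{j+1}$. The error is at most $C\delta e^{2|\lambda|}/|x|$, so some $\delta=2^{-O(p)}$ suffices. The result is a combination of $j+2$ kernels of the first type, with coefficients of size $2^{O(p)}$. Apply (2.3) to each of them.

(b) Put $\zeta=(\cos\theta,\sin\theta,t)$. As a polynomial in $t$, $G(\zeta)$ has leading coefficient $G(e_3)\ne0$ and no real zero. Hence one circle $\Lambda$ in the open upper half-plane encloses all its zeros in that half-plane, for all real $\theta$.

Write the Fourier variable as $\rho\zeta$ with $\rho>0$ and $t$ real. The Jacobian $\rho^2$ cancels the homogeneity of $F/G$. For $x_3>0$, the integral over $t$ can be moved to $\Lambda$. The integral of $e^{\mathbf i\rho\,\zeta\cdot x}$ over $\rho$ then converges absolutely, and we get

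$$\kappa(x)=\frac{\mathbf i}{(2\pi)^3}\int_0^{2\pi}\oint_\Lambda\frac{F(\zeta)}{G(\zeta)}\,\frac{dt\,d\theta}{\zeta\cdot x}.$$

For $x\in\mathcal K_{e_3}$ and $t$ on or inside $\Lambda$, we have $|\zeta\cdot x|\ge x_3\operatorname{Im}t\ge c|x|$. By compactness, the integrand is holomorphic in $\theta$ and bounded by $C/|x|$ in a fixed strip around the real axis. The trapezoidal rule in $\theta$ with $O(p)$ nodes therefore has error at most $2^{-p-1}/|x|$.

At each node, move the zeros of $G$ inside $\Lambda$ by at most $\delta$, so that they become at least $c\delta$ apart. This changes the integral by at most $C\delta/|x|$, which is acceptable for some $\delta=2^{-O(p)}$. The poles are now simple, and the residues of the modified $F/G$ are $O(\delta^{-\deg G})$. The residue theorem gives (2.4) with $\eta_m=0$. Scaling the $\zeta_m$ by a constant yields $|\zeta_m\cdot x|\le|x|$. ∎

### 2.3. Optimality of the number of planes

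For the Laplace kernel, no other choice of planes or planar functions gives a smaller order.

**Proposition 2.5.** *Fix a ball in $\mathbb R^3\setminus\{0\}$. Suppose that each of the functions $g_1,\dots,g_M$ depends only on some planar projection of $x$, and that $\big||x|^{-1}-\sum_mg_m(x)\big|\le2^{-p}$ on the ball. Then $M\ge cp-C$, where $c>0$ and $C$ depend only on the ball.*

*Proof.* Shrinking the ball, we may assume that it has center $x_0$ and radius $2\rho\le|x_0|/4$. Let $g_m$ be constant along the real unit vector $\xi_m$. Put $h=\rho/M$, and let $U$ be the result of applying the $M$ forward differences with steps $h\xi_m$ to $1/|x|$.

These differences annihilate $\sum_mg_m$, so $|U|\le2^{M-p}$ for $|x-x_0|<\rho$. For $|x|>2\rho$, the function $U$ is harmonic and bounded by $2^M/\rho$. We use propagation of smallness [16]: on a fixed compact subset of a domain, a harmonic function is bounded by a weighted geometric mean of its suprema on a fixed ball and on the domain. This gives a constant $\alpha>0$ such that

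$$|U(x)|\le C\,2^{M-\alpha p}\quad\text{for }|x|=|x_0|. \tag{2.5}$$

The component of degree $M$ in the spherical harmonic expansion of $U$ is

$$h^M\partial_{\xi_1}\cdots\partial_{\xi_M}|x|^{-1}=(-h)^M(2M-1)!!\,H(x)\,|x|^{-2M-1}.$$

Here $H$ is a homogeneous polynomial that differs from $\prod_m\xi_m\cdot x$ by a multiple of $x\cdot x$. For orthonormal $v,v'$ we thus have $H(v+\mathbf iv')=\prod_m\xi_m\cdot(v+\mathbf iv')$.

The average of $\log|\xi_m\cdot(v+\mathbf iv')|$ over all orthonormal pairs is $\log2-1>-1$. So $|H(v+\mathbf iv')|\ge e^{-M}$ for some pair. Since $2^{-M}H(v+\mathbf iv')$ is a Fourier coefficient of $H(v\cos\theta+v'\sin\theta)$, the maximum of $|H|$ on the unit sphere is at least $(2e)^{-M}$.

Finally, $h^M(2M-1)!!\ge(\rho/e)^M$, and the projection onto degree $M$ has norm at most $2M+1$ in the maximum norm. Comparison with (2.5) gives $c^M\le C(2M+1)2^{M-\alpha p}$, which proves the claim. ∎

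## 3. Proxy point compression with structured basis matrices

Fix $\zeta\in\mathbb C^3$ with $|\zeta\cdot x|\le|x|$ on $\mathbb R^3$, and write $\hat x=\zeta\cdot x$. The *proxy points* of a box $B$ are

$$z_k^B=\hat c_B+2h_Be^{2\pi\mathbf ik/N},\qquad k=1,\dots,N.$$

With $t_B(z)=(z-\hat c_B)/(2h_B)$, define

$$\ell_k^B(z)=\big(1-t_B(z)^N\big)\,\frac1{z_k^B-z}\,\frac{z_k^B-\hat c_B}{N}. \tag{3.1}$$

These are the basis functions of [23], up to diagonal scalings. The factor $1-t_B(z)^N$ turns them into the Lagrange polynomials of the proxy points. This makes the bases exactly nested, so approximation errors do not accumulate across levels.

**Lemma 3.1.** *(a) If $|t_B(z)|\le3/4$, then $\sum_k|\ell_k^B(z)|\le8$. If also $|t_B(z')|\ge2$, then*

$$\sum_{k=1}^N\frac{\ell_k^B(z)}{z_k^B-z'}=\frac{1+\varepsilon}{z-z'},\qquad |\varepsilon|=\bigg|\frac{t_B(z)^N-1}{t_B(z')^N-1}\bigg|\le\frac2{2^N-1}.$$

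*(b) We have $|t_B(z)|\le3/4$ if $z=\hat x$ with $x\in B$, or if $z$ is a proxy point of a box $B'\subsetneq B$. Moreover,*

$$\ell_k^B(z)=\sum_{l=1}^N\ell_k^B(z_l^{B'})\,\ell_l^{B'}(z)\quad\text{for all }z. \tag{3.2}$$

*Proof.* (a) Formula (3.1) gives $|\ell_k^B(z)|\le8/N$. The function $1-(z-z')\sum_k\ell_k^B(z)/(z_k^B-z')$ is a polynomial in $z$ of degree at most $N$. It vanishes at the proxy points and equals $1$ at $z'$. It is therefore $(t_B(z)^N-1)/(t_B(z')^N-1)$.

(b) Points of $B$ lie within $\frac{\sqrt3}2h_B$ of $c_B$. Since $h_{B'}\le h_B/2$, the proxy points of $B'$ lie within $\frac{\sqrt3}2(h_B-h_{B'})+2h_{B'}\le\frac32h_B$ of $\hat c_B$. Identity (3.2) holds because $\ell_k^B$ has degree less than $N$. ∎

Every factor that occurs in Lemma 3.1 is a scaled Cauchy matrix. We recall the algorithm of [8] for such matrices and verify the precision that it needs. See [15] for precision analyses of this kind.

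**Lemma 3.2.** *A Cauchy matrix $(1/(a_i-b_j))$ of size $N\times N'$ or $N'\times N$ can be applied to a vector $v$ in $O((N+N')\log^2N)$ operations. Suppose also that $|a_i|,|b_j|,|v_j|\le1$ and $|a_i-b_j|\ge c$. Then fixed-point numbers with $O(N+t+\log N')$ bits give the product within $2^{-t}$.*

*Proof.* Split the matrix into square blocks, and pad with repeated nodes and zero weights. We may then assume that $N'=N$ is a power of two.

Add the fractions $v_j/(z-b_j)$ in pairs along a binary tree. This gives $F/G$ with $G=\prod_j(z-b_j)$. Along a second tree, form the products $A$ of the factors $z-a_i$. With each $A$ of degree $k$, store the first $k$ Taylor coefficients of $1/(z^kA(1/z))$. They are obtained from the product of the two series of the children by one Newton step. With these coefficients, reducing a polynomial of degree less than $2k$ modulo $A$ takes two multiplications.

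Reducing $F$ and $G$ down the second tree gives all $F(a_i)$ and $G(a_i)$. A tree node of degree $k$ needs $O(1)$ polynomial multiplications by the FFT, so the total is $O(N\log^2N)$ operations.

For the second claim, measure polynomials by the sum of the moduli of their coefficients. At a node of degree $k$, the monic polynomials have norm at most $2^k$, the numerator has norm at most $k2^k$, and the truncated series has norm at most $4^k$. An upward step to degree $k$ thus multiplies errors by $2^{O(k)}$. A downward step is a linear map of norm $2^{O(k)}$ on the remainder. Each FFT loses only $O(\log k)$ further bits.

The product of these factors over $k=1,2,4,\dots,N$ is $2^{O(N)}$. This bounds both the intermediate values and the growth of rounding errors. The final division loses $O(N)$ bits, since $|G(a_i)|\ge c^N$. ∎

**Example 1.** Let $X\subset B$. Suppose that every $y\in Y$ satisfies $|y-c_B|\ge8h_B$ and $y-B\subset\mathcal K_{e_3}$. Let $\zeta_m\cdot x=a(\tau_m)$, and let $z_{mk}$ and $\ell_{mk}$ be the proxy points and basis functions of $B$ in the $m$th plane. By Theorem 2.2 and Lemma 3.1,

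$$\frac1{|x-y|}\approx\frac1M\sum_{m=1}^M\sum_{k=1}^N\frac{\ell_{mk}(\zeta_m\cdot x)}{\zeta_m\cdot y-z_{mk}},\qquad x\in X,\ y\in Y,$$

with relative error at most $2/(3^{M/2}-1)+4/(2^N-1)$ in every entry. For accuracy $2^{-p}$, the two factors have $MN=O(p^2)$ columns. By Lemma 3.2, they can be applied in $O((|X|+|Y|+p)\,p\log^2p)$ operations.

## 4. Multilevel compression and its cost for arbitrary point sets

By Example 1, an expansion costs about $p^2$ operations even if it serves few points. We can therefore afford only $O(n/p)$ expansions. An adaptive octree with up to $p$ points per leaf does not guarantee this, because strongly graded points produce long chains of boxes. We select the boxes that carry expansions from a sample of the points.

### 4.1. Selection of the boxes

Let $\Delta=\lceil40/\sigma\rceil$. Two boxes $Q,R$ of the same side $h$ are *near* if $\|c_Q-c_R\|_\infty\le\Delta h$. Let $\mathcal N(Q)$ be the union of the boxes near $Q$. An ordered pair $(Q,R)$ is an *interaction pair* if $Q$ and $R$ are not near but their parents are.

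Near boxes have near parents. Hence every ordered pair of distinct points belongs to $Q\times R$ for exactly one interaction pair. The boxes that form an interaction pair with $R$ tile $\mathcal N(\text{parent of }R)\setminus\mathcal N(R)$.

Assign to each interaction pair a direction $\nu$ with $\nu\cdot(c_Q-c_R)\ge|c_Q-c_R|/\sqrt3$. For $x\in Q$ and $y\in R$, the vector $x-y$ is within $\sqrt3h$ of $c_Q-c_R$. Since $|c_Q-c_R|\ge40h/\sigma$, we get

$$x-y\in\mathcal K_\nu,\qquad 38h\le|\zeta_m\cdot(x-y)|\le|x-y|\le Ch \tag{4.1}$$

for all the $\zeta_m$ that belong to $\nu$.

Order $X$ by a depth-first traversal of the boxes, so that the points of each box form an interval of the list. Call every $p$th point a *sample*. If $Q$ contains at least two samples, its *core* $Q^\circ$ is the smallest box that contains all of them. Otherwise $Q$ has no core, and we set $Q^\circ=\emptyset$. The points of $X\cap(Q\setminus Q^\circ)$ are *loose in $Q$*. An interval without samples has fewer than $p$ points, so each box has at most $2p$ loose points.

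For a core $B$, let $T_B$ be the set of points that are loose in $Q$ for some interaction pair $(Q,R)$ with $R^\circ=B$. Each point of $T_B$ arises from exactly one such pair.

**Lemma 4.1.** *For every point set $X$, the following hold.*

*(a) There are at most $n/p$ cores.*

*(b) There are $O(n/p)$ interaction pairs in which both boxes contain a sample.*

*(c) $\sum_B|T_B|=O(n)$, where the sum is over all cores.*

*(d) There are $O(np)$ pairs of points $(x,y)$ whose interaction pair $(Q,R)$ has $x$ loose in $Q$ and $y$ loose in $R$.*

*Proof.* (a) A core has at least two children that contain samples. The cores are thus branching nodes of a tree with at most $n/p$ leaves.

(b) This is a form of the linear bound on well-separated pairs [3]. List the samples as $y_1,y_2,\dots$, each time choosing the one farthest from those already listed. Let $\rho_i$ be the distance of $y_i$ from its predecessors, with $\rho_1=\infty$. For every $h$, each sample lies within distance $h$ of some $y_i$ with $\rho_i\ge h$.

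Take an interaction pair of side $h$ with samples in both boxes. There are $y_i$ and $y_j$ within distance $h$ of $Q$ and $R$, respectively, with $\rho_i,\rho_j\ge h$. By (4.1), they are distinct and at most $Ch$ apart. The later one, say $y_j$, therefore has $h\le\rho_j\le Ch$. Charge the pair to $y_j$. Each sample is charged at $O(1)$ levels, and by $O(1)$ pairs at each level.

(c) The boxes $R$ with $R^\circ=B$ form a nested chain at consecutive levels. Call $R$ *busy* if it forms an interaction pair with a box that contains a sample. By (b), all chains together have $O(n/p)$ busy boxes. Each busy box contributes $O(p)$ points.

The other boxes form maximal runs within the chains. There are $O(n/p)$ runs, by (a) and the count of busy boxes. For a run $R'\supset\dots\supset R''$, the partners of its boxes tile

$$\mathcal N(\text{parent of }R')\setminus\mathcal N(R''),$$

where the unit cube is regarded as its own parent. This set contains no sample. It is the difference of two unions of $O(1)$ boxes, so its points form $O(1)$ intervals of the list. Each run therefore contributes $O(p)$ points, whatever its length.

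(d) If $Q'\subset Q$, then $Q'^\circ\subset Q^\circ$. So a point that is loose in its box at one level stays loose at all finer levels. Let $l(x)$ be the first level at which $x$ is loose.

By symmetry, it suffices to count the pairs with $l(y)\le l(x)$. The interaction pair of $(x,y)$ has level at least $l(x)$, so the boxes of $x$ and $y$ are near at all levels coarser than $l(x)$. Thus $y$ is a loose point of one of $O(1)$ boxes of level $l(x)$ determined by $x$. This leaves $O(p)$ choices of $y$ for each $x$. ∎

Let $L$ be the first level at which no two points lie in near boxes. Then $L=O(\log(2/\delta_X))$, where $\delta_X$ is the smallest distance between two points. At each level there are at most $n$ nonempty boxes, and their neighbors are found among the children of the neighbors of their parents. The ordering, the cores, and the nonempty interaction pairs can thus be built in $O(nL)$ operations. By the proof of (b), applied to all of $X$, there are $O(n)$ such pairs. Loose points form at most two intervals per box, so the sets in (c) and (d) can then be listed in $O(np)$ operations. We call this the *tree construction*.

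### 4.2. The algorithm and its accuracy

Under inclusion, the cores form a tree in which each core has at most eight *child cores*. The *own points* of a core are those of its points that lie in no child core. Each point is an own point of at most one core.

> **Algorithm 4.1.** *Summation with planar proxy points*
>
> First add the terms $\kappa(x_i-x_j)q_j$ directly for the pairs in Lemma 4.1(d). Then do the following for each direction $\nu$ and each of its triples $(\omega,\zeta,\eta)$ in (2.4).
>
> 1. Put the charge $v_j=e^{-\eta\cdot x_j}q_j$ at $\hat x_j=\zeta\cdot x_j$, and set all potentials to zero.
> 2. For each core $B$, from the bottom up, compute the proxy charges $w_k^B=\sum_{x_j\in B}\ell_k^B(\hat x_j)v_j$. By (3.2), only the own points of $B$ and the proxy charges of its child cores are needed.
> 3. For each interaction pair $(Q,R)$ with direction $\nu$, take as sources the loose points of $R$ and the proxy points of $R^\circ$. Take as targets the loose points of $Q$ and the proxy points of $Q^\circ$. A source at $z'$ with charge $v$ adds $v/(z-z')$ to the potential of a target at $z$. Omit the pairs of two loose points.
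> 4. For each core $B$, from the top down, let $f_k$ be the potential at $z_k^B$. Add $\sum_kf_k\ell_k^B(z)$ to the potentials at its own points and at the proxy points of its child cores.
> 5. Multiply the potential of the $i$th point by $\omega e^{\eta\cdot x_i}$, and add it to the output $\tilde u_i$.

The triples depend only on $\kappa$ and $p$, and we regard them as given.

**Theorem 4.2.** *Suppose $\kappa$ has planar expansions. For a suitable $N=O(p)$ and all distinct points $x_1,\dots,x_n\in[0,1)^3$, the output of Algorithm 4.1 satisfies*

$$|\tilde u_i-u_i|\le2^{1-p}\sum_{j\ne i}\frac{|q_j|}{|x_i-x_j|},\qquad i=1,\dots,n. \tag{4.2}$$

*After the tree construction, the algorithm takes*

$$O(np\log^2p)$$

*operations, together with $O(np)$ evaluations of $\kappa$ and of the exponential function.*

*Proof.* We first bound the error. Let $(x,y)$ be a pair of points that is not treated directly, and let $(Q,R)$ be its interaction pair, with side $h$ and direction $\nu$. This pair enters the output only through the triples of $\nu$.

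By (3.2), Steps 2 and 4 introduce no approximation of their own. For each triple, the algorithm therefore replaces $1/(\hat x-\hat y)$ by one of

$$\sum_k\frac{\ell_k^{Q^\circ}(\hat x)}{z_k^{Q^\circ}-\hat y},\qquad\sum_l\frac{\ell_l^{R^\circ}(\hat y)}{\hat x-z_l^{R^\circ}},\qquad\sum_{k,l}\frac{\ell_k^{Q^\circ}(\hat x)\,\ell_l^{R^\circ}(\hat y)}{z_k^{Q^\circ}-z_l^{R^\circ}}.$$

The three cases occur when $y$ is loose, when $x$ is loose, and when neither is loose.

Each proxy point lies within $2h$ of the projected center of its core. By (4.1), the hypotheses of Lemma 3.1(a) hold, and all the denominators have modulus at least $34h$. We apply the lemma once to the first two expressions. For the third, we apply it to the sum over $l$ and then to the sum over $k$, using $\sum_k|\ell_k^{Q^\circ}(\hat x)|\le8$. In every case the error is $O(2^{-N}/h)=O(2^{-N}/|x-y|)$.

Since $\sum_m|\omega_me^{\eta_m\cdot(x-y)}|\le2^{O(p)}$, some $N=O(p)$ makes the total compression error at most $2^{-p}/|x-y|$. Adding the error in (2.4) and summing over the sources gives (4.2).

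We now count the operations for one triple, using Lemma 3.2. The factors $1-t_B^N$ in (3.1) cost $O(\log N)$ operations each.

- In Steps 2 and 4, a core with $n_B$ own points costs $O((N+n_B)\log^2N)$.
- In Step 3, each interaction between two cores costs $O(N\log^2N)$.
- In Step 3, we gather all the interactions between a core $B$ and loose points into two Cauchy matrices, one with $B$ as the source and one with $B$ as the target. They cost $O((N+|T_B|)\log^2N)$.

By Lemma 4.1(a)–(c), the sum is $O((n+Nn/p)\log^2N)=O(n\log^2p)$. There are $O(p)$ triples, and each needs $O(n)$ exponentials. By Lemma 4.1(d), the direct part needs $O(np)$ kernel evaluations and operations. ∎

For the Laplace kernel, no exponentials occur. If the charges are positive, (4.2) then bounds the relative error of every potential.

### 4.3. Finite precision

Fast polynomial arithmetic loses a number of bits proportional to the degree. All degrees in Algorithm 4.1 are $O(p)$, so this loss changes the word length only by a constant factor.

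We now assume that the coordinates and the charges are multiples of $2^{-p}$, with $|q_j|\le1$. We also assume that each value of $\kappa$ and each triple can be computed to $O(p)$ bits in $O(p\log^3p)$ bit operations. This holds for the Laplace and Stokes kernels, and for the kernels of Theorem 2.4(a) when $\lambda$ has $O(p)$ bits, because only elementary functions occur [2, 12].

**Theorem 4.3.** *Under these assumptions, all the sums (1.1) can be computed within absolute error $2^{-p}$ in $O(np^2\log^3p)$ bit operations on a random-access machine, including the tree construction.*

*Proof.* Distinct points are at least $2^{-p}$ apart. Hence $n\le2^{3p}$ and $L=O(p)$, and the tree construction takes $O(np)$ operations. Run Algorithm 4.1 with $5p+2$ in place of $p$. In exact arithmetic, (4.2) then gives error at most $2^{-p-1}$.

Each Cauchy matrix can be brought to the form required in the second part of Lemma 3.2.

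- In Steps 2 and 4, use the variable $t_B$. One set of nodes lies on the unit circle, and the other lies in the disk of radius $3/4$.
- Between a core $B$ and loose points, use the variable $1/t_B$ and the identity $1/(t-t')=t^{-1}t'^{-1}/(t'^{-1}-t^{-1})$. One set lies on the unit circle, and the other lies in the disk of radius $1/2$.
- Between two cores, translate and divide by $Ch$. By (4.1), the sets are bounded and separated by a constant.

The diagonal scalings that arise have size at most $2^{O(p)}$.

An error in any intermediate vector passes through at most $L$ upward transfers, one interaction, at most $L$ downward transfers, and the final scaling. By Lemma 3.1, the upward transfers have $1$-norm at most $8$, and the downward transfers have $\infty$-norm at most $8$. The other matrices have dimensions and entries bounded by $2^{O(p)}$. The error is thus amplified by at most $2^{O(p)}$. The same bounds show that all intermediate vectors have size $2^{O(p)}$.

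There are $2^{O(p)}$ products in all, so it suffices to compute each within $2^{-Cp}$ for a large constant $C$. By Lemma 3.2, numbers with $O(p)$ bits achieve this. An operation on such numbers takes $O(p\log p)$ bit operations [2, 12], and the claim follows from Theorem 4.2. ∎

**Remark 4.4.** Coulomb forces can be computed at the same cost. Add the points $x_i+2^{-Cp}e_k$, $k=1,2,3$, with zero charge, and apply Theorem 4.3 with a constant multiple of $p$. Then subtract the contribution of $x_i$ at these points and take difference quotients.

## 5. General kernels and higher dimensions

The cost per point in Theorem 4.2 is about the square root of the rank. We now show that this relation persists for other kernels. Throughout this section $d\ge2$, the points lie in $[0,1)^d$, and the input has $p$ bits as in Section 4.3.

Polynomials in several variables take the place of Cauchy matrices. The next lemma follows the method of Kedlaya and Umans [14]. Its part on $V$ is contained in the work of Ghosh, Harsha, Herdade, Kumar, and Saptharishi [9]. We give a proof because we also need $V^T$.

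**Lemma 5.1.** *Fix $k$ and $\delta>0$. Let $P=O(p)$ and $s\le p^{O(1)}$. Let $y_1,\dots,y_s\in\mathbb C^k$ satisfy $\|y_j\|_\infty\le1/2$, and let $V=(y_j^\alpha)$ with $\alpha\in\{0,\dots,P-1\}^k$. For any constant $C$, the product of $V$ or $V^T$ with a vector of size at most $2^{Cp}$ can be computed within $2^{-Cp}$ in $O((s+p^k)p^{1+\delta})$ bit operations.*

*Proof.* Fix an integer $J>3/\delta$ and put $D=\lceil P^{1/J}\rceil$. Write the exponents in base $D$. Then $y^\alpha$ becomes a monomial of degree less than $D$ in each of $kJ$ new variables, namely the $D^l$th powers of the coordinates of $y$ for $0\le l<J$.

Round the new variables and the vector to $O(p)$ bits, and clear the denominators. Up to scalings by powers of two, we obtain an exact problem over $\mathbb Z[\mathbf i]$ whose inputs and outputs have $O(Dp)$ bits.

Solve this problem modulo the primes $\ell\equiv1\pmod4$ up to $O(Dp)$. Fast remaindering and Chinese remaindering take nearly linear time per number. Since $\mathbb Z[\mathbf i]/(\ell)\cong\mathbb F_\ell^2$, each prime gives two problems over $\mathbb F_\ell$. Lift their data to integers in $[0,\ell)$. The lifted outputs have $O(D\log p)$ bits, so they are determined by their residues modulo the primes $\ell'$ up to $O(D\log p)$.

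Modulo $\ell'$, every row of the matrix is a row of the $kJ$-fold Kronecker power of the $\ell'\times D$ Vandermonde matrix on $\mathbb F_{\ell'}$. Applying the Kronecker factors one at a time, we multiply by the matrix or its transpose in $O(s+(D\log p)^{kJ+1})$ operations in $\mathbb F_{\ell'}$. Up to powers of $\log p$, the total is $Dp\cdot D\cdot(s+Dp^k)$. Since $D^3=O(p^{3/J})$, this proves the claim. ∎

We replace Definition 2.3 by the following hypothesis. The set $\mathbb R^d\setminus\{0\}$ is covered by finitely many fixed open cones. On each cone, for $2^{-p-1}\le|x|\le\sqrt d$,

$$\Big|\kappa(x)-\sum_{m=1}^Mg_m(A_mx)\Big|\le2^{-(d+2)p}. \tag{5.1}$$

Here $A_m\in\mathbb C^{k\times d}$, $\|A_m\|_\infty\le1$, and $M\le p^{O(1)}$. Each $g_m$ is holomorphic and bounded by $2^{O(p)}$ on the polydisk with center $A_mx$ and radius $\sigma|x|$. The matrices $A_m$, and the values of $\kappa$ and $g_m$, can be computed to $O(p)$ bits in $p^{1+o(1)}$ bit operations each.

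**Theorem 5.2.** *Assume this hypothesis. Let $p\le s\le p^{O(1)}$, and let $n_s$ be the number of boxes with more than $s$ points. For every fixed $\delta>0$, the sums (1.1) can be computed within $2^{-p}$ in*

$$O\big(\,[\,ns+n_sM(s+p^k)\,]\,p^{1+\delta}\big)$$

*bit operations.*

*Proof.* Choose the constant $\Delta>4/\sigma$ so large that, for each interaction pair, $Q-R$ lies in one of the cones. The tree construction takes $O(np)$ operations. Call a box *heavy* if it has more than $s$ points, and *light* otherwise.

Sum the interaction pairs with two light boxes directly. The proof of Lemma 4.1(d), with "lies in a light box" in place of "is loose", bounds the number of terms by $O(ns)$.

There remain $O(n_s)$ interaction pairs. Call a box *active* if it is heavy, is a child of a heavy box, or belongs to one of these pairs. There are $O(n_s)$ active boxes. We treat each cone and each term of (5.1) separately. In a box $B$, we use the coordinates $y=A_m(x-c_B)/h_B$, which satisfy $\|y\|_\infty\le1/2$.

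For a pair $(Q,R)$ of nonempty boxes of side $h$, the function $z\mapsto g_m(A_m(c_Q-c_R)+hz)$ is holomorphic and bounded by $2^{O(p)}$ for $\|z\|_\infty\le4$. An FFT of $P^k$ values on the unit torus gives a polynomial $\sum_{|\gamma|<P}a_\gamma z^\gamma$ that approximates it within $2^{O(p)-P}$ for $\|z\|_\infty\le1$. Take $P=O(p)$ large enough. For a target with coordinates $y$ and a source with coordinates $y'$,

$$\sum_{|\gamma|<P}a_\gamma(y-y')^\gamma=\sum_{|\alpha+\beta|<P}(\alpha+\beta)!\,a_{\alpha+\beta}\,\frac{y^\alpha}{\alpha!}\,\frac{(-y')^\beta}{\beta!}.$$

So one scaled convolution converts the moments $\sum_jq_jy_j'^{\beta}$ of $R$ into a polynomial on $Q$.

Compute the moments of light active boxes by Lemma 5.1, and those of heavy boxes from their children. After the conversions, pass the polynomials of heavy boxes down to their children. Evaluate the polynomials of light active boxes at their points by Lemma 5.1.

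The change of coordinates between a parent and a child has the form $y=(y'+e)/2$ with $\|e\|_\infty\le1/2$. By the binomial theorem, it acts as a scaled convolution. It has $\infty$-norm at most $1$ on moments and $1$-norm at most $1$ on coefficients. Errors are therefore amplified by at most $2^{O(p)}$ over all levels. With $O(p\log p)$ bits to accommodate the factorials, each convolution takes $p^{k+1+o(1)}$ bit operations.

Each active box thus costs $O((s+p^k)p^{1+\delta})$ for each term. Since $n\le2^{dp}$, the error from (5.1) is at most $2^{-2p}$ in every sum. ∎

Suppose the points are quasi-uniform on a fixed Lipschitz curve, surface, or domain of dimension $d'$. Then $O(h^{-d'})$ boxes of side $h$ are nonempty, and such a box can be heavy only if $nh^{d'}\ge cs$. Summing over the levels gives $n_s=O(n/s)$.

**Corollary 5.3.** *Fix $\delta>0$.*

*(a) Suppose that, for $0<|x|\le\sqrt d$, the kernel $\kappa$ extends holomorphically to the polydisk with center $x$ and radius $\sigma|x|$. Suppose it is bounded there by $C|x|^{-C}$ and can be evaluated there as above. Then (1.1) can be computed within $2^{-p}$ in $O(np^{d/2+1+\delta})$ bit operations for quasi-uniform points, and in $O(np^{(d+1)/2+1+\delta})$ bit operations for arbitrary points.*

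*(b) For $\kappa(x)=|x|^{2-d}$ with $d\ge3$ and quasi-uniform points, $O(np^{(d-1)/2+1+\delta})$ bit operations suffice.*

Part (a) applies, for example, to rational powers of $|x|$, to thin-plate splines, and to multiquadrics.

*Proof.* (a) Take $M=1$, $k=d$, and $A_1=I$. For quasi-uniform points, choose $s=\lceil p^{d/2}\rceil$. In general there are $O(p)$ levels, so $n_s=O(np/s)$, and we choose $s=\lceil p^{(d+1)/2}\rceil$.

(b) We use a formula of Bateman's type. By rotation, it suffices to treat a narrow cone around $e_1$. Let $k=\lfloor d/2\rfloor$ and $w_j=x_{2j-1}+\mathbf ix_{2j}$. For $|\tau_2|=\dots=|\tau_k|=1$, put

$$a_j=\bar w_1-w_j/\tau_j\quad(2\le j\le k),\qquad b=w_1+\sum_{j=2}^k\tau_j\bar w_j.$$

Let $f$ be holomorphic on the values that $b$ takes for $|\tau_j|\le1$. By the Cauchy integral formula, the mean of $f(b)/(a_2\cdots a_k)$ over the $\tau_j$ is

$$\bar w_1^{\,1-k}\,f\Big(\sum_{j=1}^k|w_j|^2\big/\bar w_1\Big).$$

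If $d=2k$, the choice $f(b)=b^{1-k}$ gives $|x|^{2-d}$.

If $d=2k+1$, take $f(b)=(b+2\mu x_d-\mu^2\bar w_1)^{-k}$ with $|\mu-1|=1$. The mean is then $\bar w_1\big(|x|^2-(\mu\bar w_1-x_d)^2\big)^{-k}$. Its integral over $\mu$ equals $2\pi\mathbf i$ times the residue of $(|x|^2-v^2)^{-k}$ at $v=|x|$. This is a nonzero constant times $|x|^{2-d}$.

In both cases, $|x|^{2-d}$ is an integral over a torus of dimension $d-1-k$. The integrand is a weighted product of negative powers of $k$ linear forms in $x$. At $x=e_1$, these forms have modulus at least $1$ on the torus. They therefore have modulus at least $|x|/2$ on a narrow cone and on a complex neighborhood of the torus.

After scaling the forms by a constant, the trapezoidal rule gives (5.1) with $M=O(p^{d-1-k})$. Since $d-1-k\le(d-1)/2$, Theorem 5.2 with $s=\lceil p^{(d-1)/2}\rceil$ proves the claim. ∎

## 6. Conclusions

The numerical rank of a kernel does not determine the cost of summing it. For the standard three-dimensional kernels, a contour integral reduces the problem to $O(p)$ planar Cauchy problems, and proxy points solve each of them in $O(n\log^2p)$ operations. This lowers the cost from $O(np^2)$ to $O(np\log^2p)$ for all point sets, and the gain survives in finite precision. For general analytic kernels on quasi-uniform points, the exponent of $p$ is essentially halved as well, although the constants in Lemma 5.1 are very large.

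Proposition 2.5 shows that the number of planes cannot be reduced. It is not a lower bound for all algorithms, and we do not know whether $O(np^{1-\delta})$ operations are possible in three dimensions. It also remains to find the precision at which an implementation of Algorithm 4.1 overtakes existing fast multipole codes.
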